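\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{Rem}{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\Mod{\mathrm{Mod}}
\def\id{\mathrm{id}}
\def\ba{\mathbf{a}}
\def\bb{\mathbf{b}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}

\title{Fiber sums and the diffeomorphism types of bidouble covers of the quadric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $k\geq 2$, we study the simply connected complex surfaces obtained from $\PP^1\times\PP^1$ by extracting the square roots of $k$ polynomials of bidegrees $(2a_j,2b_j)$. For $k=2$ these are Catanese's simple bidouble covers. Assuming $a_j\geq 2$ and $b_j\geq 4$, we show that two such surfaces, with the same $k$ and the same total bidegree, are diffeomorphic as soon as they are homeomorphic. They are then symplectomorphic for their canonical K\"ahler forms. The proof passes back and forth between the fibrations defined by the two rulings, and it applies even when the corresponding fibrations of the two surfaces are not isomorphic.
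\end{abstract}
\maketitle

\section{Introduction}

This paper applies a method of Terry Fuller \cite{Fuller} to a problem about the surfaces introduced by Fabrizio Catanese in \cite{Cat84}. Fuller identified the total spaces of an infinite family of Lefschetz pencils by presenting them as branched covers of ruled surfaces, and then rearranging the branch set until a second fibration, a fiber sum of standard pieces, came into view. Catanese's surfaces are the \emph{simple bidouble covers}
$$z^2=f(x,y),\qquad w^2=g(x,y)$$
of $\PP^1\times\PP^1$, where $f$ and $g$ have bidegrees $(2a,2b)$ and $(2c,2d)$. They are simply connected, and their homeomorphism type is determined by the three numbers
$$a+c,\qquad b+d,\qquad ab+cd.$$
Many quadruples share these numbers while belonging to different components of the moduli space (\cite{Cat84}, \cite{Man94}). Seiberg--Witten invariants do not separate the resulting surfaces, and the problem is to decide whether they are diffeomorphic. Homeomorphic bidouble covers were proposed in \cite{Cat02} as test cases for the smooth classification of surfaces of general type.

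The closest earlier result is due to Catanese and Bronis\l aw Wajnryb \cite{CW}, who obtained diffeomorphisms when $b=d$. In that case the fiber of the projection to $x$ has a symmetry exchanging $z$ and $w$. They showed that it lies in the monodromy group, so that a lemma of Denis Auroux \cite{Aur03} identifies the Lefschetz fibrations. The symplectic question was left open there and in \cite{CLW}. Recently Anar Akhmedov, Auroux and Ludmil Katzarkov settled the analogous smooth and symplectic questions for Horikawa surfaces (\cite{AK}, \cite{AAK}), by showing that one particular Luttinger surgery is trivial. To our knowledge, the problem has remained open for bidouble covers with $a\neq c$ and $b\neq d$. Here there is no symmetry to use, and the Lefschetz fibrations of homeomorphic surfaces need not be isomorphic.

We show that for $a,c\geq 2$ and $b,d\geq 4$ the three numbers above determine the diffeomorphism type, and even the canonical symplectic structure. The same holds with any number of square roots. In Section~\ref{sec:curves} we study the curves which occur as fibers. In Section~\ref{sec:manifolds} we attach a symplectic fiber sum to any list of involutions of such a curve, and recognize the covers of the quadric among these sums. Most of the sums are not covers of the quadric, but those we use contain a large piece which is, and on that piece the second ruling is available. As in \cite{Fuller}, the comparison is made by cutting the base of a branched cover and changing from one fibration to another. One ruling lets us conjugate a single involution, and the other lets two involutions trade fixed points. The main theorem, Theorem~\ref{thm:main}, is proved in Section~\ref{sec:theorem} by alternating these moves. The last section gives an example and discusses covers of different total bidegree, which our theorem does not compare.

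For fiber sums and Lefschetz fibrations we refer to \cite{GS}. We use Moser's theorem, the symplectic neighborhood and isotopy extension theorems, and the flux homomorphism as in \cite{MS}.

Throughout, $k\geq 2$, $N=2^k$, and $G=(\Z/2)^k$ has generators $e_1,\dots,e_k$. For $\bb\in\Z^k$ we put $|\bb|=\sum b_j$, and $\bb\geq n$ means that every entry is at least $n$. We write $\one=(1,\dots,1)$, and $\delta_j$ for the $j$th unit vector. The mapping class group of $F$ is $\Mod(F)$.

\section{Standard covers of the sphere}\label{sec:curves}

In this section we define the fibers of our surfaces and prove three lemmas about them.

\subsection{The curves $F_\kappa$}
A \emph{slit sphere} is a Riemann sphere $\Sigma$, viewed as an orbifold with $2v$ cone points of order two, together with an orbifold area form and $v$ disjoint arcs in $\C$, the \emph{slits}, joining the cone points in pairs. We assume that each cone point has a holomorphic uniformizing chart in which the area form is Euclidean and the slit is straight. By Moser's theorem, any bijection between the slits of two slit spheres of equal area is induced by an area-preserving orbifold diffeomorphism.

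A \emph{coloring} $\kappa$ assigns a color in $\{1,\dots,k\}$ to each slit, using every color. Its \emph{type} is $\bb$, where $b_j$ is the number of slits of color $j$. Cut $\Sigma\times G$ along the slits, and reglue across each slit of color $j$ by the translation $e_j$. The result is a connected $G$-cover $\pi\colon F_\kappa\to\Sigma$, namely the curve
$$z_j^2=q_j(y),\qquad j=1,\dots,k,$$
where $q_j$ is the monic polynomial whose roots are the cone points of color $j$.

Assume $v\geq 4$ and put $r=v-2$. The curve $F_\kappa$ has Euler characteristic $-Nr$, and it inherits three structures from $\Sigma$.
\begin{itemize}
\item[(1)] The area form.
\item[(2)] A primitive $\theta$ of the area form on the bundle $P(F_\kappa)$ of oriented tangent directions. Indeed, the Seifert manifold $P(\Sigma)$ is a rational homology sphere, so the pullback of the area form to it has a primitive, unique up to exact forms. We lift this primitive to $P(F_\kappa)$.
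\item[(3)] An $r$-spin structure. The form $\eta=dy/(z_1\cdots z_k)$ has divisor $r\pi^{-1}(\infty)$, so winding numbers of curves with respect to $\eta$ are defined modulo $r$. This is the spin structure given by the $r$th root $H=\pi^*\OO(1)$ of the canonical bundle.
\end{itemize}
On the sheet labeled by $g\in G$ we have $\eta=\pm dy/\sqrt{q_1\cdots q_k}$, with a sign depending only on $g$. Thus the area form, $\theta$ and $\eta$ are the same on the cut surface for every coloring.

An \emph{equivalence} $F_\kappa\to F_{\kappa'}$ is an area-preserving diffeomorphism which preserves the spin structure, and preserves $\theta$ up to an exact form. Any lift of an area-preserving orbifold diffeomorphism of $\Sigma$ is an equivalence, because $H$ varies continuously as the cone points move.

The role of $\theta$ is to keep track of flux, much as in Seidel's notion of a monotone symplectomorphism \cite{Seidel}. We have $H^1(P(F_\kappa);\R)=H^1(F_\kappa;\R)$, and for a symplectic isotopy $\varphi_t$ starting at the identity, Cartan's formula gives
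\begin{equation}\label{eq:flux}
[\varphi_1^*\theta-\theta]=\mathrm{Flux}(\varphi_t).
\end{equation}
Hence a self-equivalence which is isotopic to the identity is Hamiltonian.

\subsection{Generators}
By an \emph{arc} we mean an embedded arc in $\C$ which joins two cone points and meets no others. A \emph{lift} of an arc is a component of its preimage, which is a simple closed curve. We will often impose the following condition on a type:
\begin{equation}\label{eq:star}
b_i+b_j\geq 4\quad\text{for some } i\neq j. \tag{$*$}
\end{equation}

A nonseparating curve of winding number zero is called \emph{admissible}. We need two theorems of Aaron Calderon and Nick Salter.
\begin{itemize}
\item[(A)] On a closed surface of genus at least $5$, the stabilizer of an $r$-spin structure is generated by Dehn twists about admissible curves \cite{CS21}.
\item[(B)] Suppose a framed surface with boundary is built from admissible curves as follows. Begin with a regular neighborhood, of genus at least $5$, of curves which meet pairwise at most once and whose intersection graph is a tree containing the $E_6$ diagram. Then successively add neighborhoods of curves, each meeting the preceding surface in a single essential arc. Then the twists about all these curves generate the stabilizer of the framing relative to the boundary (\cite{CS23}, Theorem B).
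\end{itemize}
Theorem (B) has been used to compute the monodromy of linear systems, for instance in \cite{BS}. For $k=2$, the configuration of curves below is the one in \cite{CW}.

\begin{Lem}\label{lem:generators}
If the type of $\kappa$ satisfies \eqref{eq:star}, then every mapping class of $F_\kappa$ which preserves the spin structure is a product of Dehn twists about lifts of arcs and their inverses.
\end{Lem}

\begin{proof}
Let $F^\circ$ be the preimage of a large disk in $\C$, framed by $\eta$. If an arc has an endpoint of color $j$, then $e_j$ carries each of its lifts to itself with the opposite orientation. Since $e_j^*\eta=-\eta$, each lift has winding number zero.

Choose a point $o\in\C$ and $k$ paths from $o$, otherwise disjoint, such that the $j$th path runs through all the cone points of color $j$ and ends at the last one. Then $F^\circ$ is a regular neighborhood of the preimage of this tree. Call the segment from $o$ to the first cone point of a path its \emph{leg}. The preimage of the legs is the edge graph $Q_k$ of the $k$-cube, with vertex set $G$. The union of two legs is an arc, whose lifts are square faces of the cube. The rest of the $j$th path consists of $2b_j-1$ arcs. Their lifts form one linear chain of $2b_j-1$ circles for each edge of $Q_k$ in direction $j$, and the first circle of this chain crosses that edge once, at its midpoint. Every square and every circle crosses another such curve exactly once, so all are admissible.

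Renumber so that $b_1+b_2\geq 4$ and $b_1\geq 2$. Begin with a square $Q_2$ in directions $1,2$ and its four chains. The intersection graph is a star with two arms of length $2b_1-1\geq 3$ and two of length $2b_2-1\geq 1$, so it contains $E_6$. The regular neighborhood has genus $2(b_1+b_2)-3\geq 5$.

To pass from $Q_m$ to $Q_{m+1}$, add the squares $E\times[0,1]$ one at a time, where $E$ runs over the edges of $Q_m$. After each square, add the chains on its new edges, one circle at a time. Each new square meets the preceding graph in a path of one, two or three edges containing $E\times 0$, and each new circle meets it in a point. So each new curve meets the preceding surface in a single arc. This arc is essential, since it crosses an earlier curve exactly once. By (B), our twists generate the stabilizer of the framing of $F^\circ$. In particular they generate the twist about every admissible curve in $F^\circ$.

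An admissible curve in $F_\kappa$ can be isotoped into $F^\circ$, where its winding number is a multiple of $r$. Being nonseparating, it can be pushed across a zero of $\eta$ from either side, which changes the winding number by $\pm r$. So it is isotopic to an admissible curve in $F^\circ$, and (A) finishes the proof.
\end{proof}

\subsection{Changing colors}
Let $\kappa,\kappa'$ be colorings of $\Sigma$, of types $\bb,\bb'$.

\begin{Lem}\label{lem:conjugate}
If $b_i=b'_j$, there is an equivalence $F_\kappa\to F_{\kappa'}$ carrying $e_i$ to $e_j$.
\end{Lem}

\begin{proof}
Put $n=b_i$. Consider triples $(\bar F,R,\bar H)$, where $\bar F$ is a Riemann surface of Euler characteristic $-\frac N2(r-n)$, $R$ is a reduced divisor of degree $Nn$, and $\bar H$ is a line bundle with $\bar H^{2r}\cong K_{\bar F}^2(R)$. Such a triple determines a double cover branched along $R$, defined by the square root $\bar H^r\otimes K_{\bar F}^{-1}$ of $\OO(R)$. The pullback of $\bar H$ is an $r$th root of the canonical bundle of this cover. Both $(F_\kappa,e_i,H)$ and $(F_{\kappa'},e_j,H)$ arise in this way, with $\bar H$ the pullback of $\OO(1)$ to the quotient curve.

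The space of triples is connected. Indeed, the space of pairs $(\bar F,R)$ is connected, and for a given pair the choices of $\bar H$ form a torsor over $H^1(\bar F;\Z/2r)$. Moving one point of $R$ around a loop translates $\bar H$ by the Poincar\'e dual of that loop, so all choices are connected to one another.

A path of triples now gives a diffeomorphism $\varphi\colon F_\kappa\to F_{\kappa'}$ which matches the involutions and the spin structures. By the equivariant Moser theorem we may take it to preserve area. The class $[\varphi^*\theta-\theta]$ is $e_i$-invariant. By \eqref{eq:flux}, it can be cancelled by composing $\varphi$ with the symplectic flow of an $e_i$-invariant closed $1$-form, which commutes with $e_i$.
\end{proof}

When $r$ is even, the spin structure reduces modulo $2$ to the theta characteristic $H^{r/2}$, whose Arf invariant is the parity of $h^0(H^{r/2})$ (\cite{Atiyah}, \cite{Johnson}). Put $b_I=\sum_{j\in I}b_j$. Since $\pi_*\OO=\bigoplus_I\OO(-b_I)$, pairing each subset $I$ with its complement gives
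$$h^0(H^{r/2})=\sum_{I\subset\{1,\dots,k\}}\max\left(0,\tfrac v2-b_I\right)=\sum_{I\subset\{1,\dots,k-1\}}\left|\tfrac v2-b_I\right|.$$
Modulo $2$, this is $2^{k-2}(v+b_1+\dots+b_{k-1})$. Therefore
\begin{equation}\label{eq:arf}
\mathrm{Arf}(F_\kappa)\equiv b_1 \text{ if } k=2,\qquad \mathrm{Arf}(F_\kappa)\equiv 0\text{ if }k\geq 3.
\end{equation}

\begin{Lem}[The Recoloring Lemma]\label{lem:recolor}
Let $D\subset\C$ be a disk which contains at least three slits and whose boundary meets no slit. Suppose that $\kappa$ and $\kappa'$ agree outside $D$, and that both use every color inside $D$. If $k=2$ and $v$ is even, suppose also that $b_1\equiv b_1'\pmod 2$. Then there is an equivalence $F_\kappa\to F_{\kappa'}$ which is the identity over a neighborhood of the closure of $\Sigma\setminus D$. The same map remains an equivalence if the colors outside $D$ are changed in the same way on both sides.
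\end{Lem}

\begin{proof}
Let $T,T'$ be the preimages of $D$, and let $m\geq 3$ be the number of slits in $D$. These surfaces are connected, of genus $1+\frac N2(m-2)\geq 2$. Their boundary collars are identified with each other, together with the area form, $\theta$ and $\eta$.

On a connected surface of genus at least $2$ with nonempty boundary, the $r$-spin structures with a given boundary condition form one orbit of the mapping class group if $r$ is odd, and two orbits if $r$ is even (\cite{RW}, Theorem 2.9). In the even case, glue on the rest of $F_\kappa$ and take the Arf invariant. The result is constant on orbits, and it takes both values, as we see by altering the structure on one handle of $T$. So it distinguishes the two orbits. By \eqref{eq:arf}, there is in all cases a diffeomorphism $\varphi\colon T\to T'$, equal to the identity near the boundary, which matches the spin structures relative to the boundary.

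By Moser's theorem we may assume that $\varphi$ preserves area. The closed form $\varphi^*\theta-\theta$ vanishes near the boundary, so it defines a class in $H^1(P(T),\partial P(T);\R)=H^1(T,\partial T;\R)$. We cancel this class by the flow of a closed $1$-form supported in the interior of $T$. Now $\varphi$ preserves all three structures relative to the boundary, and both assertions follow.
\end{proof}

Let $F$ be one of the curves $F_\kappa$. An involution of $F$ has \emph{weight} $n$ if some equivalence $F\to F_{\kappa'}$ carries it to a generator $e_j$ with $b'_j=n$. It then has $Nn$ fixed points. By Lemma~\ref{lem:conjugate}, two involutions of the same weight are conjugate by a self-equivalence of $F$. We say that $k$ involutions form a \emph{block} of type $\bb'$ if a single equivalence $F\to F_{\kappa'}$ carries them to $e_1,\dots,e_k$.

\section{The manifolds $X(\iota_1,\dots,\iota_u)$}\label{sec:manifolds}

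Let $\iota_1,\dots,\iota_u$ be symplectic involutions of a closed surface $F$, and let $B$ be a slit sphere with slits $I_1,\dots,I_u$. Cut $B\times F$, with its product symplectic form, along each $I_i\times F$, and reglue by $\iota_i$. Over an endpoint of $I_i$ the result is modeled on $(D^2\times F)/(-1,\iota_i)$. It is thus a symplectic orbifold with isolated singular points of type $\C^2/\pm1$, which we call nodes.

We smooth the nodes as follows. The map $(\xi,\zeta)\mapsto w=(\xi^2,\zeta^2,\sqrt2\,\xi\zeta)$ identifies $\C^2/\pm1$ with the cone $Q(w)=w_3^2-2w_1w_2=0$. Since $|w|=|\xi|^2+|\zeta|^2$, the standard form is the restriction of the K\"ahler form $\varpi=\frac i2\partial\bar\partial|w|$ on $\C^3\setminus 0$. In a Darboux chart at each node, replace the cone by
$$\{Q(w)=\eps\chi(w)\},$$
where $\chi$ is a cutoff function equal to $1$ near the origin. For small $\eps\neq0$ this is a smooth symplectic submanifold of $\C^3\setminus0$. We denote the resulting closed symplectic manifold by $X(\iota_1,\dots,\iota_u)$.

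Any two sets of choices are joined by a path, after shrinking. The cohomology class is constant along the path, since $\varpi$ is exact and the link of a node is a rational homology sphere. So up to symplectomorphism, $X(\iota_1,\dots,\iota_u)$ depends only on the area of $B$ and on the unordered list of involutions, taken up to simultaneous symplectic conjugation.

\begin{Rem}
The manifold $X(\iota)$ is a blown-up ruled surface of the kind used by Fintushel and Stern in \cite{FS}, and $X(\iota_1,\dots,\iota_u)$ is a fiber sum of these. When $\iota$ is hyperelliptic of genus $h$, $X(\iota)$ is the manifold $H_h$ of \cite{Fuller}.
\end{Rem}

\subsection{A branched cover description}
For $\ba,\bb\geq1$, put $u=|\ba|$ and $v=|\bb|$. Let $S(\ba,\bb)$ be a smooth surface
$$z_j^2=f_j(x,y),\qquad f_j\in H^0(\PP^1\times\PP^1,\OO(2a_j,2b_j)),\qquad j=1,\dots,k.$$
The smooth surfaces of this form make up a connected family. They are iterated double covers with ample branch curves, and so are simply connected. The canonical bundle is the pullback of $\OO(u-2,v-2)$, which is ample for $u,v\geq3$. A \emph{canonical form} is a K\"ahler form in the canonical class. By Moser's theorem its symplectomorphism type depends only on $\ba$ and $\bb$ (compare \cite{Cat02}).

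Let $\lambda$ be a coloring of $B$ of type $\ba$, with associated $G$-cover $C_\lambda$, and let $\kappa$ be a coloring of $\Sigma$ of type $\bb$. Assign to each slit of $B$ of color $j$ the involution $e_j$ of $F_\kappa$, and call the resulting manifold $X(\lambda,\kappa)$. Before smoothing, it is
$$S_0=(C_\lambda\times F_\kappa)/G=\{z_j^2=p_j(x)q_j(y)\},$$
the cover of $B\times\Sigma$ branched along a grid of colored lines. This description is symmetric in $B$ and $\Sigma$. There are $2N\,\ba\cdot\bb$ nodes, lying over the crossings of lines of the same color. Smoothing a node adds $\frac32$ to the orbifold Euler characteristic, so
\begin{equation}\label{eq:euler}
e(X(\lambda,\kappa))=N\big((u-2)(v-2)+3\,\ba\cdot\bb\big).
\end{equation}

\begin{Prop}\label{prop:kahler}
Let $B$ and $\Sigma$ have areas $\alpha_1$ and $\alpha_2$. There is a smooth family of symplectic manifolds, with constant cohomology class, joining $X(\lambda,\kappa)$ to $S(\ba,\bb)$ with a K\"ahler form in the pullback of the class $(\alpha_1,\alpha_2)$. The fibers over finitely many given points of $B$, away from the slits, extend over this family as disjoint framed symplectic surfaces, ending at the corresponding fibers of $x$.
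\end{Prop}

\begin{proof}
Consider the threefold $\mathcal S=\{z_j^2=p_jq_j+tf_j\}$, for general $f_j$ and small $t$. It is smooth, and the critical points of $t$ are the nodes of $S_0$. At each node, the Euclidean charts of $B$ and $\Sigma$ give holomorphic functions $w$ on $S_0$ as above. Extend them to holomorphic coordinates on $\mathcal S$. Then $t=UQ(w)$, where $U$ is a unit.

Near $S_0$, away from the nodes, there is a closed $2$-form $\Omega$ on $\mathcal S$ which restricts to the orbifold form on $S_0$ and equals $\varpi$ on punctured balls about the nodes. To construct it, pull back the orbifold form by a tubular retraction outside small balls. On a shell about each ball, this pullback differs from $\varpi$ by the differential of a $1$-form vanishing along $S_0$, and we cut off that $1$-form.

Take $\chi$ to be supported where $\Omega=\varpi$, and consider
$$X_s=\{t=\eps(\chi U^{1-s}+s(1-\chi))\},\qquad 0\leq s\leq1.$$
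For small $\eps$, each $X_s$ is a smooth complex hypersurface where $\chi=1$, and is $C^1$-close to $S_0$ elsewhere. So each is symplectic for $\Omega$, and the class of $\Omega|_{X_s}$ is constant. It is the stated class, as one checks away from the nodes. Now $X_0=X(\lambda,\kappa)$, while $X_1$ is a surface $S(\ba,\bb)$ whose complex structure is tamed by $\Omega$. Linear interpolation joins $\Omega|_{X_1}$ to a K\"ahler form in its class. The given fibers of $x$, framed by $dx$, remain smooth and symplectic throughout.
\end{proof}

\subsection{A twisting lemma}
The next result is a symplectic counterpart of the lemma of Auroux used in \cite{CW}. No assumption is made on the areas of $B$ and $\Sigma$.

\begin{Lem}[The Twisting Lemma]\label{lem:twist}
Suppose the type of $\kappa$ satisfies \eqref{eq:star}, and let $x_0,x_1\in B$ be distinct points away from the slits. For every self-equivalence $\psi$ of $F_\kappa$, there is a symplectomorphism of $X=X(\lambda,\kappa)$ which equals $\id\times\psi$ near the fiber over $x_0$ and the identity near the fiber over $x_1$. The same holds with the roles of $B$ and $\Sigma$ interchanged.
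\end{Lem}

\begin{proof}
Let $F$ and $Z$ be the fibers over $x_0$ and $x_1$. Call a symplectomorphism $\varphi$ of $F$ \emph{realized} if the conclusion holds for it. Realized maps form a group. This group contains the Hamiltonian diffeomorphisms, since we can multiply a Hamiltonian on $F$ by a cutoff function on $B$.

\emph{Step 1: Loops of surfaces.} Let $M\subset\Mod(F)$ be the group of monodromies of loops, based at $F$, of framed symplectic surfaces in $X\setminus Z$. We claim that $M$ contains the Dehn twist about each lift of each arc.

By Moser's theorem and isotopy extension, $M$ does not change when $(X,\omega,F,Z)$ is deformed with $[\omega]$ constant. By Proposition~\ref{prop:kahler} we may therefore work in $S(\ba,\bb)$. Given an arc, slide one endpoint along it until it reaches the other. This gives a path $(q_1^s,\dots,q_k^s)$, $0\leq s\leq 1$, of equations for the fiber. For each $s$, the tuples $(f_j)$ restricting to $(q_j^s)$ on $x=x_0$ form an affine space. Those which define a smooth surface, with a smooth fiber over $x_1$, form a Zariski open subset. This subset is nonempty by Bertini's theorem, because $a_j\geq1$. (For $s=1$ we also take the $x$-derivatives of the $f_j$ at the collision point to be general.) Hence the path lifts to a path of smooth surfaces, which we equip with K\"ahler forms in the fixed class.

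In the last surface, the fiber over $x_0$ is nodal, the function $x$ is Morse at its nodes, and the vanishing cycles are the lifts of the arc. We may take $F$ to be the nearby fiber $x=x_0+\eps$. Let $\chi$ be a cutoff function about one of these nodes, and consider
$$\{x=x_0+\eps(1+\chi\cdot(e^{i\tau}-1))\},\qquad 0\leq\tau\leq2\pi.$$
For small $\eps$ these surfaces are smooth complex curves near the nodes, and are $C^1$-close to the fiber over $x_0$ elsewhere. They form a loop of symplectic surfaces, framed by their defining functions. Its monodromy is the Dehn twist about the chosen vanishing cycle, which proves the claim.

\emph{Step 2: Every class in $M$ has a realized representative.} Parametrize a loop by area-preserving embeddings $j_t\colon F\to X\setminus Z$, with $j_0$ the inclusion. After precomposing with a symplectic isotopy of $F$, we may assume that the closed $1$-forms $j_t^*(\omega(\partial_tj_t,\cdot))$ are exact. Put $\varphi=j_1$. Extend the $j_t$ to symplectic embeddings $J_t\colon D^2\times F\to X\setminus Z$, for a small disk $D^2$, compatibly with the framings and with $J_0$ the given product neighborhood. Since the framing returns to itself, uniqueness of symplectic neighborhoods lets us arrange that $J_1=J_0\circ(\id\times\varphi)$. The isotopy $J_t$ is generated by closed $1$-forms which are exact on $F$, hence on $D^2\times F$. Cutting off their primitives gives a Hamiltonian diffeomorphism of $X$ which realizes $\varphi$.

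\emph{Step 3: A realized map preserves $\theta$ up to an exact form.} Let $h$ realize $\varphi$, and put $V=X\setminus F$. The corresponding part of $S_0$ has real first cohomology $H^1(\C)\oplus H^1(F)^G=0$. Removing or smoothing nodes does not change this, so $H^1(V;\R)=0$. On $V$, both $[\omega]$ and $c_1$ are multiples of the pullback of $c_1(\OO(0,1))$, and $c_1\neq0$ there because $v>2$.

Let $\Lambda\to V$ be the bundle of oriented Lagrangian planes. It is an $S^2$-bundle over the circle bundle of $\det TV$. The Gysin sequence shows that $H^1(\Lambda;\R)=0$ and that $\omega$ pulls back to an exact form $d\Theta$. Consequently $h$, which acts naturally on $\Lambda$, preserves $\Theta$ up to an exact form. The same argument applies to the action of $G$ by the maps $\id\times g$, on the complement in $V$ of invariant neighborhoods of the smoothed nodes.

Embed $P(F)$ in $\Lambda$, over a fiber close to $F$, by adding a fixed real direction in the base to each tangent direction. Then $\varphi$ and $G$ preserve $\Theta|_{P(F)}$ up to exact forms. The closed form $\Theta|_{P(F)}-\theta$ therefore has its class in $H^1(F;\R)^G=0$. So $\varphi^*\theta-\theta$ is exact.

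Finally, by Lemma~\ref{lem:generators} and Steps 1 and 2, $\psi$ is isotopic to a realized map $\varphi$. By Step 3 and \eqref{eq:flux}, $\varphi^{-1}\psi$ is Hamiltonian. Hence $\psi$ is realized.
\end{proof}

We will apply this lemma to pieces of larger manifolds. Suppose two disjoint disks, whose boundaries meet no slit, are removed from a slit sphere, and that the remaining slits use every color. Collapsing the two boundary circles to points $x_0,x_1$ gives a slit sphere of smaller area. The Twisting Lemma then provides a symplectomorphism of the part lying over the annulus which is $\id\times\psi$ near one boundary component and the identity near the other.

\begin{Lem}[The Replacement Lemma]\label{lem:replace}
Suppose $\iota_1,\dots,\iota_k$ form a block whose type satisfies \eqref{eq:star}. For $i>k$, replacing $\iota_i$ by another involution of the same weight does not change the symplectomorphism type of $X(\iota_1,\dots,\iota_u)$.
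\end{Lem}

\begin{proof}
The new involution is $\psi\iota_i\psi^{-1}$ for a self-equivalence $\psi$. Choose disjoint disks in $B$, the first containing only $I_i$ and the second containing all other slits outside the block. Over the remaining annulus, use the symplectomorphism provided by the Twisting Lemma. Extend it by $\id\times\psi$ over the first disk and by the identity over the second.
\end{proof}

\begin{Rem}
For $k=2$ and $b_1=b_2\geq2$, the generators $e_1$ and $e_2$ have the same weight, and this lemma already identifies the surfaces of \cite{CW}. In general it cannot suffice, since it never changes a weight. For that we need the second ruling.
\end{Rem}

\section{From one ruling to the other}\label{sec:theorem}

We can now state the classification.

\begin{Thm}\label{thm:main}
Let $k\geq2$, and let $\ba,\ba',\bb,\bb'\in\Z^k$ satisfy $\ba,\ba'\geq2$ and $\bb,\bb'\geq4$. Assume that $|\ba|=|\ba'|$ and $|\bb|=|\bb'|$. The following are equivalent.
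\begin{itemize}
\item[(a)] $\ba\cdot\bb=\ba'\cdot\bb'$.
\item[(b)] $S(\ba,\bb)$ and $S(\ba',\bb')$ are homeomorphic.
\item[(c)] $S(\ba,\bb)$ and $S(\ba',\bb')$ are diffeomorphic.
\item[(d)] $S(\ba,\bb)$ and $S(\ba',\bb')$, with their canonical forms, are symplectomorphic.
\end{itemize}
\end{Thm}

We first note a consequence which makes no assumption on the total bidegree.

\begin{Cor}\label{cor:count}
Consider the simple bidouble covers with $a,b,c,d\geq4$ having given values of $K^2$, of $\chi(\OO)$, and of the divisibility $\ell$ of $K$. If $K^2/8\ell^2$ has $m$ distinct prime factors, these surfaces fall into at most $\max(1,2^{m-1})$ canonical symplectomorphism types. In particular, they are all diffeomorphic if $K^2/8\ell^2$ is a prime power.
\end{Cor}

\begin{proof}
With $u=a+c$ and $v=b+d$, we have $K^2=8(u-2)(v-2)$ and $\chi(\OO)=(u-2)(v-2)+ab+cd$. Moreover $\ell=\gcd(u-2,v-2)$ by \cite{Cat86}. So $ab+cd$ is determined, and $(u-2)/\ell$ and $(v-2)/\ell$ are coprime integers with product $K^2/8\ell^2$. This leaves at most $\max(1,2^{m-1})$ unordered pairs $\{u,v\}$. Apply Theorem~\ref{thm:main}, after interchanging $x$ and $y$ if necessary.
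\end{proof}

\subsection{An exchange lemma}
Let $D_1,D_2\subset\C$ be disjoint disks in $\Sigma$ whose boundaries meet no slit, and let $\Sigma_0$ be the closure of their complement. Suppose $\kappa$ uses every color on $\Sigma_0$. Write $F_\kappa=F_0\cup T_1\cup T_2$ for the corresponding decomposition. A symplectic involution of $F_\kappa$ is \emph{adapted of color $j$} if it agrees with $e_j$ on a neighborhood of $F_0$. It then preserves $T_1$ and $T_2$.

\begin{Lem}[The Exchange Lemma]\label{lem:exchange}
Let $\iota_1,\dots,\iota_u$ be adapted, with $a_j\geq1$ of them of color $j$, and suppose $\ba$ satisfies \eqref{eq:star}. The following operations preserve the symplectomorphism type of $X(\iota_1,\dots,\iota_u)$.
\begin{itemize}
\item[(a)] Interchange the restrictions to $T_1$ of two involutions of the same color.
\item[(b)] Suppose that $k=2$, that $a_1=a_2$, and that each involution of color $j$ equals $e_j$ on $T_1$ as well. Switch the colors of all slits in $D_1$, and let each involution of color $j$ act by $e_j$ on the new cover of $D_1$, leaving it unchanged elsewhere.
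\end{itemize}
\end{Lem}

\begin{proof}
Color each slit of $B$ by the color of its involution, and let $C$ be the resulting $G$-cover of $B$. The decomposition of the fiber gives
$$X(\iota_1,\dots,\iota_u)=Y_0\cup Y_1\cup Y_2,$$
where $Y_0$ is the smoothing of $(C\times F_0)/G$. Thus $Y_0$ is a branched cover of $B\times\Sigma_0$, and it fibers over $\Sigma_0$ with general fiber $C$. Since $F_\kappa\to\Sigma$ is a trivial cover near $\partial D_l$, the pieces $Y_0$ and $Y_l$ meet along a collar which is the symplectic product of $C$ and an annulus.

For (a), let $\beta$ be an area-preserving orbifold diffeomorphism of $B$ which interchanges the two slits in question and preserves the others. The map $\beta\times\id$ of $B\times T_1$ induces a symplectomorphism from $Y_1$ to the corresponding piece $Y_1'$ of the new manifold. On the collar it is $\tilde\beta\times\id$, where $\tilde\beta$ is the lift of $\beta$ to $C$ given by $\beta\times\id$ on $B\times G$.

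For (b), let $\beta$ interchange the slits of color $1$ with those of color $2$, and let $\sigma$ be the automorphism of $G$ interchanging $e_1$ and $e_2$. The map $(x,y,g)\mapsto(\beta(x),y,\sigma(g))$ of $B\times D_1\times G$ carries the gluings defining $Y_1$ to those defining $Y_1'$. On the collar it is again $\tilde\beta\times\id$, where now $\tilde\beta$ is given by $\beta\times\sigma$.

In both cases we transport the smoothings of the nodes by these maps. The lift $\tilde\beta$ is a self-equivalence of $C$. Apply the Twisting Lemma, with the rulings interchanged, to extend $\tilde\beta\times\id$ over $Y_0$ so that it is the identity near $Y_2$. Then extend by the identity over $Y_2$.
\end{proof}

We next use part (a) to move weight from one involution to another. Assume $v\geq4k$ and $v\geq9$. We refer to $k=2$ with $v$ even as the \emph{even case}. In that case fix a residue $\epsilon$ modulo $2$ and put $s=2$. Otherwise put $s=1$. Call a type $\bb$ with $|\bb|=v$ \emph{allowed} if $\bb\geq3$ and, in the even case, $b_1\equiv\epsilon$. The entries of allowed types form an arithmetic progression $W$ of step $s$. It consists of the integers $n$ with $3\leq n\leq v-3(k-1)$, subject to $n\equiv\epsilon$ in the even case.

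\begin{Prop}\label{prop:transfer}
Let $\ba'\geq2$, let $\bb'$ be allowed, and put $u=|\ba'|$. Suppose the list $\iota_1,\dots,\iota_u$ contains a block of allowed type, that all its weights lie in $W$, and that their sum is $\ba'\cdot\bb'$. Then $X(\iota_1,\dots,\iota_u)$ is symplectomorphic to $X(\lambda',\kappa')$, where $\lambda'$ and $\kappa'$ have types $\ba'$ and $\bb'$.
\end{Prop}

\begin{proof}
Choose the disks so that $\Sigma_0$ contains $k$ slits, $D_1$ contains $k+s$, and $D_2$ contains the remaining $v-2k-s\geq3$. Give the slits in $\Sigma_0$ one color each. Every allowed type has an entry $b_j\geq3+s$, and for any such $j$ we can write
\begin{equation}\label{eq:split}
\bb=\one+(\one+s\delta_j)+\mathbf p,\qquad\mathbf p\geq1.
\end{equation}
We realize this by a coloring with types $\one+s\delta_j$ on $D_1$ and $\mathbf p$ on $D_2$. We may assume that the block consists of the generators of such a cover $F$. Apply the Recoloring Lemma separately to $D_1$ and $D_2$, fixing one identification for each coloring of each disk. This identifies all the covers \eqref{eq:split} with $F$, by equivalences which are the identity near $F_0$. Their generators become adapted involutions of $F$.

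We claim that, with a block of allowed type held fixed, the manifold depends only on the sum of the other weights. Suppose two involutions outside the block have weights $n$ and $n'$, with $n+s$ and $n'-s$ in $W$. There is an allowed type with $b_1=n$ and $b_2\geq3+s$, which we write as in \eqref{eq:split} with $j=2$. There is also one with $b_1=n'\geq3+s$, which we write with $j=1$. By the Replacement Lemma, we may take our two involutions to be the generators $e_1$ of these two covers. We may likewise take all the other involutions outside the block to be adapted of color $1$.

The colors of the list now have type $(u-k+1,1,\dots,1)$, which satisfies \eqref{eq:star}. Apply Lemma~\ref{lem:exchange}(a) to the two chosen involutions. They become the generators $e_1$ of the covers obtained by interchanging the two colorings of $D_1$, so their weights become $n+s$ and $n'-s$. Any two lists in $W$ of equal length and sum are connected by such steps. Together with the Replacement Lemma, this proves the claim.

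Let $e'_1,\dots,e'_k$ be a block of type $\bb'$ on $F$, which exists by the identifications above. Every block has total weight $v$. Holding the original block fixed, we may therefore replace the other $u-k$ involutions by $a'_j-1$ copies of each $e'_j$. Since $\ba'\geq2$, the new list contains the block $e'_1,\dots,e'_k$. Now hold this block fixed, and again replace the other $u-k$ involutions by $a'_j-1$ copies of each $e'_j$. The result is $X(\lambda',\kappa')$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Clearly (d) implies (c) and (c) implies (b). By \eqref{eq:euler} and Proposition~\ref{prop:kahler}, (b) implies (a).

Assume (a), and put $u=|\ba|$ and $v=|\bb|$. Give $B$ area $u-2$ and $\Sigma$ area $v-2$. By Proposition~\ref{prop:kahler} and Moser's theorem, the two surfaces with their canonical forms are symplectomorphic to $X(\lambda,\kappa)$ and $X(\lambda',\kappa')$, for colorings of the given types. The first is defined by a list of $a_j$ copies of each $e_j$. This list contains a block of type $\bb$ and has total weight $\ba\cdot\bb$.

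If $v=8$, then $k=2$ and $\bb=\bb'=(4,4)$. All weights equal $4$, and the Replacement Lemma proves (d). Otherwise $v\geq9$ and $v\geq4k$. Outside the even case, both $\bb$ and $\bb'$ are allowed. In the even case they are both allowed, for $\epsilon\equiv b_1'$, provided that $b_1\equiv b_1'\pmod2$. Proposition~\ref{prop:transfer} then proves (d).

There remains the even case with $b_1\not\equiv b_1'\pmod2$, where the Arf invariants of the fibers differ. Since $b_1\equiv b_2$, we have $\ba\cdot\bb\equiv ub_1$, and similarly $\ba'\cdot\bb'\equiv ub_1'$. So $u$ is even. After renumbering the colors of the first surface, we may assume $a_1\geq a_2$.

Choose new disks so that $\Sigma_0$ contains one slit of each color and $D_1$ contains a single slit, of color $1$. Then $\kappa$ has type $(b_1-2,b_2-1)$ on $D_2$. Let $\bar\kappa$ agree with $\kappa$ outside $D_2$ and have type $(b_2-2,b_1-1)$ on $D_2$, so that its total type is $(b_2,b_1)$. The Recoloring Lemma carries the second generator of $F_{\bar\kappa}$ to an adapted involution $\bar e_2$ of $F_\kappa$. It has color $2$ and weight $b_1$, and it equals $e_2$ on $T_1$.

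By the Replacement Lemma, we may substitute $\bar e_2$ for $(a_1-a_2)/2$ of the copies of $e_1$, keeping a block fixed. There are now $u/2\geq2$ involutions of each color, so Lemma~\ref{lem:exchange}(b) applies. It changes the slit in $D_1$ from color $1$ to color $2$. The pair $e_1,e_2$ becomes a block of type $(b_1-1,b_2+1)$. By the last assertion of the Recoloring Lemma, $\bar e_2$ becomes an involution of weight $b_1+1$.

Half of the weights have decreased by one and half have increased by one, so their sum is unchanged. Since $\bb\geq4$, the new weights $b_1-1$, $b_1+1$ and $b_2+1$ all lie between $3$ and $v-3$, and they all have the parity of $b_1'$. Proposition~\ref{prop:transfer} now applies with $\epsilon\equiv b_1'$, and gives (d). \qed

\section{Remarks}\label{sec:remarks}

\subsection{Fibrations and pencils}
Consider the bidouble covers with
$$(a,b,c,d)=(6,8,4,4)\qquad\text{and}\qquad(a,b,c,d)=(7,7,3,5).$$
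Both have $a+c=10$, $b+d=12$ and $ab+cd=64$, so that $K^2=640$ and $\chi(\OO)=144$. By Theorem~\ref{thm:main} they are canonically symplectomorphic. The rulings give each of them a fibration of genus $21$ and one of genus $17$. Each surface has a unique spin structure, which induces on these fibers the theta characteristic $H^{r/2}$. By \eqref{eq:arf}, both fibers of the first surface have Arf invariant $0$, while both fibers of the second have Arf invariant $1$. Hence no diffeomorphism matches either pair of fibrations, or their Lefschetz perturbations. A Hurwitz equivalence of the kind constructed in \cite{CW} does not exist for this pair.

The situation changes for pencils of high degree. By Donaldson's asymptotic uniqueness theorem (see the discussion in \cite{Aur06}), canonically symplectomorphic surfaces have isomorphic generic pencils in $|mK|$ for large $m$. It would be interesting to know the least $m$ for which this holds in the example above.

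\subsection{Other bidegrees}
Our moves preserve the genus of the fiber, so they say nothing about covers of different total bidegree. We do not know whether the bound in Corollary~\ref{cor:count} can always be replaced by $1$.

There is some evidence that it can. A bidouble cover with $a=b=2$, which lies outside the range of Theorem~\ref{thm:main}, is a double cover of a K3 surface. It is branched along a curve in $|2L|$, where $L$ has square $4cd$ and divisibility $\gcd(c,d)$. The moduli space of K3 surfaces with a primitive polarization of given degree is connected. So the deformation type of this cover depends only on $cd$ and $\gcd(c,d)$, and the total bidegree is not a diffeomorphism invariant in general. If this change of rulings could be combined with the Exchange Lemma, one might hope to classify all simple bidouble covers by $K^2$, $\chi(\OO)$ and the divisibility of $K$.

\end{document}
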